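\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\rel}[1]{\langle #1\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}

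\begin{document}
\title[Typical transformations over non-archimedean local fields]{On typical smooth and polynomial transformations of compact-open subsets of non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a ``regular or stochastic'' theorem, of the kind conjectured by Palis for real maps, over non-archimedean local fields of odd residue characteristic and for any number of critical points. We show that almost every $\C^3$, smooth, or analytic map on a compact-open set, and almost every tame polynomial of any given degree, satisfies the Collet--Eckmann condition. For a transformation satisfying this condition, Haar-almost every orbit either converges to a cycle or an odometer, or is equidistributed for one of finitely many absolutely continuous invariant measures, each Bernoulli and exponentially mixing up to a period. We also exhibit a family of polynomial maps of $\ZZ_p$ in which recurrent critical points occur with positive probability.
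\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The dynamics of $p$-adic maps with respect to Haar measure is well understood in two regimes. Maps that do not expand distances behave like odometers; see Anashin \cite{Anashin}, Bryk and Silva \cite{BS}, and Fan and Liao \cite{FL}. Expanding maps behave like shifts; see Woodcock and Smart \cite{WS} and Fan, Liao, Wang and Zhou \cite{FLWZ}. Kingsbery, Levin, Preygel and Silva \cite{KLPS} proved that these two regimes account for all measure-preserving $\C^1$ transformations of a compact-open subset of a local field: each splits into finitely many local isometries and ergodic Markov shifts. Preserving Haar measure is a strong restriction, however, and in particular it forbids critical points. For rational maps whose critical points in the Julia set are eventually periodic, Fan, Liao, Nie and Wang \cite{FLNW1,FLNW2} have obtained countable Markov models and, under further hypotheses, statistical laws for equilibrium states. But critical points can also be recurrent, as in the examples of Rivera-Letelier \cite{RL}. This leaves the basic question: what does a typical orbit of a typical map do?

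For real maps, Palis \cite{Palis} conjectured that typically finitely many measures describe almost all orbits. In the quadratic family, Jakobson \cite{Jakobson} found absolutely continuous invariant measures for a set of parameters of positive measure, Lyubich \cite{Lyubich} proved that almost every map is either regular or stochastic, and Avila and Moreira \cite{AM} proved that almost every non-regular map satisfies the Collet--Eckmann condition with polynomial recurrence. See Avila, Lyubich and de Melo \cite{ALM} for other families with one critical point. We prove the counterparts of these theorems over a non-archimedean local field $K$ of odd residue characteristic $p$, with no restriction on the number of critical points. We know of no earlier result of this type over a non-archimedean field, even for one critical point.

Theorem~\ref{thm:smooth} states that almost every $\C^3$ map on a compact-open subset of $K$ is Collet--Eckmann. Here ``almost every'' refers to Haar measure on an arbitrary compact module of functions with dense span, so the theorem covers random Mahler series in each regularity class from $\C^3$ to entire. Theorem~\ref{thm:poly} gives the same conclusion for almost every tame polynomial of any fixed degree. This includes almost every polynomial of degree less than $p$, and almost every polynomial map $\ZZ_p\to\ZZ_p$ of degree at most $2p-2$. Theorem~\ref{thm:structure} describes the dynamics of Collet--Eckmann transformations. Almost every orbit either enters one of finitely many periodic balls with $1$-Lipschitz return map, or is equidistributed for one of finitely many absolutely continuous invariant measures, which are Bernoulli and exponentially mixing up to a period. Thus the dichotomy of \cite{KLPS} survives for typical maps, with no invariant measure given in advance. Proposition~\ref{prop:example} shows that recurrent critical points cannot be avoided in such a statement. We do not treat $p=2$, nor polynomials of a fixed degree that are not tame, nor the stochastic stability that is also part of Palis's conjecture.

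Several of our ideas have precedents. The partitions of parameter space are modelled on Lyubich's parapuzzle \cite{Parapuzzle}, and the use of nearby regular parameters to exclude bad combinatorics is familiar from Avila, Lyubich and Shen \cite{ALS}. Graphs on the critical set that record return maps are used $p$-adically, for a different purpose, by Fan, Nie and Wang \cite{FNW}. Proposition~\ref{prop:frame} contains a smooth version of Benedetto's theorem on wandering domains \cite{Benedetto}. Our transversality argument is an ultrametric form of the contraction of Thurston's pullback operator \cite{DH,Tsujii}; for earlier work on tame polynomials and their perturbations see Trucco \cite{Trucco} and Kiwi and Nie \cite{KN}. The main new point is that the digits of all the critical values, read in suitable moving coordinates and in a suitable order, are exactly independent and uniform, however the critical orbits interact.

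The paper is arranged as follows. Section~\ref{sec:walks} collects facts on random walks and Markov towers, and Section~\ref{sec:notation} fixes analytic notation. Section~\ref{sec:frames} builds Markov partitions in the presence of critical points, and Section~\ref{sec:structure} uses them to prove the structure theorem.

Section~\ref{sec:full}, the core of the paper, treats families in which the critical values move independently. Sections~\ref{sec:smooth} and~\ref{sec:poly} reduce the smooth and the polynomial cases to such families. Section~\ref{sec:example} works out an explicit family on $\ZZ_p$.

\section{Random walks and Markov towers}\label{sec:walks}
To a sequence $\eps_0,\eps_1,\ldots$ in $\{0,1\}$ we attach the \emph{reflected walk} $W$ given by $W(0)=0$ and
\[ W(j+1)=\begin{cases} W(j)+1 & \text{if } \eps_j=1,\\ \max(W(j)-1,0) & \text{if } \eps_j=0.\end{cases} \]

\begin{lemma}\label{lem:walk}
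Let $q\geq 3$, and let the $\eps_j$ be independent, each equal to $1$ with probability $1/q$. Then:
\begin{enumerate}
\item With probability $\frac{q-2}{q-1}\geq\frac12$, we have $\eps_0+\cdots+\eps_{j-1}\leq j/2$ for all $j$;
\item Almost surely $W(j)=O(\log j)$ and $\sum_{i<j}W(i)^3=O(j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the gambler's ruin formula, the partial sums of the $2\eps_j-1$ ever reach $k\geq0$ with probability $(q-1)^{-k}$. The case $k=1$ is (i). Reversing time shows that $W(j)\geq k$ with probability at most $(q-1)^{-k}$, so the Borel--Cantelli lemma gives the first half of (ii). The second half is the ergodic theorem for the irreducible Markov chain $W$, whose stationary distribution is geometric.
\end{proof}

Let $I$ be a countable set with a positive probability vector, and let $R:I\to\ZZ_{\geq1}$ be integrable. The associated \emph{tower} is
\[ \Sigma=\{(\omega,n):\omega\in I^{\NN},\ 0\leq n<R(\omega_0)\}. \]
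The tower map $F$ raises $n$ by $1$ when this is possible, and otherwise shifts $\omega$ and resets $n$ to $0$. It preserves the normalized product of Bernoulli measure and counting measure. Let $N$ be the greatest common divisor of the values of $R$, and let $\Sigma_0$ be the set where $N\mid n$. A bounded real function $\varphi$ on $\Sigma$ is \emph{H\"older} if $|\varphi(\omega,n)-\varphi(\omega',n)|$ is uniformly exponentially small in the number of initial symbols shared by $\omega$ and $\omega'$.

\begin{prop}\label{prop:tower}
Suppose that the probability of $\{R>n\}$ decays exponentially. Then $F$ is ergodic, and $(\Sigma_0,F^N)$ has exponential decay of correlations for H\"older functions. Every non-trivial factor of $(\Sigma_0,F^N)$ has Bernoulli natural extension.
\end{prop}
\begin{proof}
The tower is an irreducible stationary Markov shift of period $N$ on the states $(\omega_0,n)$. So $F$ is ergodic and $(\Sigma_0,F^N)$ is a mixing Markov shift with countably many states. The natural extensions of such shifts, and their factors, are Bernoulli \cite{FO,Ornstein}. The decay of correlations is \cite[Theorem 3]{Young}, applied to the aperiodic tower with return time $R/N$.
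\end{proof}

\section{Analytic preliminaries and notation}\label{sec:notation}
Throughout, $K$ is a non-archimedean local field, of any characteristic, with ring of integers $\OO$, maximal ideal $\pp$, and residue field $\FF_q$ of \emph{odd} characteristic $p$. We normalize the absolute value so that $\VV=|K^\times|=q^{\ZZ}$, and Haar measure $\mu$ so that $\mu(\OO)=1$.

A \emph{ball} is a set $B=B_r(x)=\{y\in K:|y-x|\leq r\}$ with $r\in\VV$, and we write $\rad B=r$. It is the union of $q$ balls of radius $r/q$, its \emph{children}, and it is a child of its \emph{parent} $B^+$. A ball $B'\subseteq B$ of radius $q^{-i}r$ has \emph{generation $i$ in $B$}. A \emph{similarity} is a map that multiplies all distances by a constant. It sends a ball onto a ball, sends children onto children, and multiplies $\mu$ by the same constant (compare \cite[Lemma 5.1]{KLPS}).

Let $X\subseteq K$ be compact-open. We write $f[x_0,\ldots,x_k]$ for the divided differences of $f:X\to K$. The map $f$ is $\C^3$ if those with $k\leq3$ extend continuously to $X^{k+1}$, and then $\|f\|$ is the largest of their absolute values. This makes $\C^3(X)$ a Banach space; see \cite{Schikhof}. Let $\Crit(f)=\{c\in X:f'(c)=0\}$. We call $f$ \emph{Morse} if $f''(c)=2f[c,c,c]\neq0$ at each critical point $c$; there are then finitely many.

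\begin{lemma}\label{lem:sard}
If $f,u\in\C^3(X)$ and $u'$ has no zero, then $f+tu$ is Morse for almost every $t\in K$.
\end{lemma}
\begin{proof}
The exceptional $t$ are critical values of the $\C^1$ function $h=-f'/u'$. For any $\eta>0$, this function is $\eta$-Lipschitz on every sufficiently small ball meeting $\{h'=0\}$. So its critical values have measure at most $\eta\mu(X)$.
\end{proof}

We say that $f$ is \emph{regular} on a ball $Q$, with constant $\lambda$, if
\[ |f[x,y]|=\lambda>|f[x,y,z]|\rad Q\qquad\text{for all }x,y,z\in Q. \]
We say that $f$ is \emph{quadratic} on $Q$, with constant $\lambda$, if $Q$ contains a critical point $c$ and
\[ |f[x,y,z]|=\lambda>|f[x,y,z,w]|\rad Q\qquad\text{for all }x,y,z,w\in Q. \]
In the quadratic case all second divided differences on $Q$ lie in one coset of $1+\pp$, and
\begin{equation}\label{eq:dd}
f[x,y]=(x-c)f[c,c,x]+(y-c)f[c,x,y].
\end{equation}
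Hence $|f(x)-f(c)|=\lambda|x-c|^2$, and $f$ is $\lambda r$-Lipschitz on $B_r(c)\subseteq Q$. Since $|2|=1$, it also follows that $f$ is regular, with constant $\lambda|x-c|$, on every ball in $Q$ that contains $x$ but not $c$.

In either case, for a ball $B\subseteq Q$ we put $f_*B=f(B)$ if $B$ contains no critical point, and $f_*B_r(c)=B_{\lambda r^2}(f(c))$ otherwise. We will use the following properties without comment:
\begin{enumerate}
\item $f$ maps $B$ into $f_*B$ with Lipschitz constant $\rad f_*B/\rad B$;
\item If $B'\subseteq B$ then $f_*B'\subseteq f_*B$;
\item A child of $B$ containing no critical point is mapped by a similarity onto a child of $f_*B$.
\end{enumerate}

We do not require $f(X)\subseteq X$; an orbit ends when it leaves $X$.

\begin{defn}
A ball $B\subseteq X$ is \emph{trapping} if, for some $n\geq1$, the iterate $f^n$ is defined and $1$-Lipschitz on $B$ and maps $B$ into itself. A point is \emph{trapped} if its orbit leaves $X$ or enters a trapping ball. We write $J(f)$ for the set of points of $X$ that are not trapped.
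\end{defn}

The set $J(f)$ is compact and forward invariant. By the strong triangle inequality, a trapping ball for $f$ is trapping for all maps near $f$. So a compact set of trapped points remains trapped for all maps near $f$. The return map of a trapping ball acts on the finite set of its sub-balls of each generation. The $\omega$-limit set of an orbit entering it is therefore an inverse limit of cycles, that is, a periodic orbit or an odometer.

\begin{defn}
A Morse map $f$ is \emph{Collet--Eckmann} if there are $\gamma>1$ and $A>0$ such that, for each critical point $c\in J(f)$ and all large $n$,
\begin{equation}\label{eq:CE}
|(f^n)'(f(c))|\geq\gamma^n\qquad\text{and}\qquad\dist\big(f^n(f(c)),\Crit(f)\big)\geq n^{-A}.
\end{equation}
\end{defn}

Note that we include polynomial recurrence in the definition, and that the condition holds vacuously when every critical point is trapped.

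\section{Markov frames for maps with critical points}\label{sec:frames}
\begin{defn}
A \emph{frame} is a partition of $X$ into finitely many balls, called \emph{cells}, each labelled \emph{regular}, \emph{critical}, or a \emph{sink}, together with the following data. Call a cell \emph{live} if it is not a sink, and call a ball in $X$ \emph{large} if it properly contains a cell. For each live cell $Q$ we are given $\lambda_Q\in\VV$ and a ball $Q^\dagger$, which is large or a live cell. We require that:
\begin{enumerate}
\item Every large ball contains a live cell;
\item $\rad Q^\dagger=\lambda_Q\rad Q$ for regular $Q$, and $\rad Q^\dagger=q\lambda_Q(\rad Q)^2$ for critical $Q$;
\item The map $Q\mapsto Q^\dagger$ has no cycle made of regular cells.
\end{enumerate}
A map $g\in\C^3(X)$ is \emph{adapted} to the frame if on each live cell $Q$ it is regular or quadratic, according to the label, with constant $\lambda_Q$, and $g(Q)\subseteq Q^\dagger$.
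\end{defn}

Being adapted is an open condition. Indeed, on a critical cell $g'$ is a similarity onto a ball about $0$, so the critical point persists.

\begin{prop}\label{prop:frame}
Every Morse map $f$ is adapted to a frame whose live cells are exactly the cells meeting $J(f)$, and whose critical cells are exactly the cells containing a critical point that lies in $J(f)$. The live cells may be taken arbitrarily small.
\end{prop}
\begin{proof}
For all small $\delta\in\VV$, the set $X$ is a union of $\delta$-balls, on each of which $f$ is regular or quadratic. To see this, first fix a ball about each critical point on which $f$ is quadratic, and note that $|f'|$ is bounded below elsewhere. Decreasing $\delta$, we may assume that the $\delta$-balls about trapped critical points miss $J(f)$, and that $f_*B\subseteq X$ whenever $B$ meets $J(f)$ and $\rad B\leq\delta$.

We claim that for such a ball $B$, some $B_n=f_*^nB$ has radius greater than $\delta$. Suppose not. Let $\widehat B_n$ be the smallest ball containing $B_n$ that contains a critical point or has radius $\delta$, and put $\theta_n=\rad B_n/\rad\widehat B_n$. On $\widehat B_n$ the map $f$ has Lipschitz constant $\rad B_{n+1}/\rad B_n$. As $\theta_n\in\VV$ and $\theta_n\leq1$, there are infinitely many $n$ with $\theta_n\geq\theta_k$ for all $k\geq n$. For these $n$, induction on $k$ shows that $f^{k-n}$ maps $\widehat B_n$ into $\widehat B_k$ with Lipschitz constant
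\[ \rad B_k/\rad B_n\leq\rad\widehat B_k/\rad\widehat B_n. \]
Infinitely many of these balls $\widehat B_n$ coincide or contain the same critical point, and their radii cannot increase forever. So $\widehat B_k\subseteq\widehat B_n$ for two such indices $n<k$. Then $\widehat B_n$ is a trapping ball meeting $J(f)$, which is absurd.

Let $\mathcal T$ be the set of balls in $X$ that contain some $f_*^nB$, where $B$ is a $\delta$-ball meeting $J(f)$ and $n\geq0$ runs up to the first time that the radius exceeds $\delta$. By the claim, $\mathcal T$ is finite. Its members meet $J(f)$, and $f_*$ sends its members of radius at most $\delta$ into $\mathcal T$. Take as cells the maximal balls in $X$ that are not in $\mathcal T$, labelled as in the statement. The large balls are then the members of $\mathcal T$.

A live cell $Q$ has radius less than $\delta$, so $Q^+$ and $f_*Q^+$ belong to $\mathcal T$. Let $Q^\dagger$ be the child of $f_*Q^+$ containing $f(Q)$. It has the required radius and meets $J(f)$, so it is large or a live cell. Finally, a cycle of regular cells would consist of trapping balls.
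\end{proof}

For the rest of this section we fix a frame and an adapted map $g$. We index the critical cells as $U_c$, $c\in C$, and put $m=\#C$ and $r_c=\rad U_c^\dagger$. We use the letter $c$ also for the critical point of $g$ in $U_c$, and put $v_c=g(c)$. For $k,j\geq0$ let
\[ U_c(k)=B_{q^{-k}\rad U_c}(c),\qquad V_c(j)=B_{q^{-j}r_c}(v_c),\qquad\text{so that}\qquad g_*U_c(k)=V_c(2k+1). \]
We call $U_c(k)$ a \emph{central} ball of \emph{depth} $k$. Other balls are given depth $0$.

A ball in $X$ is \emph{terminal} if it is large, central, or contained in a sink. A non-terminal ball is mapped by a similarity onto a ball in $X$, and its sub-balls are non-terminal. If some iterate $g^n(B)$, $n\geq0$, is terminal, we call the first one the \emph{target} $T(B)$ of $B$, and write $\tau(B)$ for the corresponding $n$.

The \emph{chain} of a large or central ball $Z$ is the sequence $Z_1=Z$, $Z_{i+1}=T(g_*Z_i)$, continued as long as $Z_i$ is central and the next target exists. We call it \emph{finite} if it ends in a large ball $Z_l$. Its \emph{duration} is then
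\[ \sigma(Z)=\sum_{i<l}\big(1+\tau(g_*Z_i)\big). \]

\begin{lemma}\label{lem:child}
Suppose that $T(B)$ has a finite chain $Z_1,\ldots,Z_l$, and let $n_0$ be the number of cells. Then each child $B'$ of $B$ has a target, $\tau(B)\leq\tau(B')\leq\tau(B)+\sigma(Z_1)+n_0$, and one of the following holds:
\begin{enumerate}
\item $l>1$, the target $T(B')$ is the central child of $Z_1$, and $\tau(B')=\tau(B)$;
\item $T(B')$ is the central child of some $Z_i$ with $1<i<l$;
\item $T(B')$ is a large ball, a critical cell, or a sink.
\end{enumerate}
If $l>1$, exactly one child satisfies (i). Each iterate of $B'$ preceding its target is a regular cell, a non-central child of some $Z_i$ with $i<l$, or a child of an iterate of $B$ or of some $g_*Z_i$ preceding the target of that ball.
\end{lemma}
\begin{proof}
The ball $B'$ travels with $B$ and arrives at a child of $Z_1$. Suppose that it has arrived at a child of $Z_i$ with $i<l$. If this child is central, it is the target. Otherwise it is mapped onto a child of $g_*Z_i$, travels with that ball, and arrives at a child of $Z_{i+1}$. A child of $Z_l$ is large or a cell, and a regular cell becomes large or critical within $n_0$ steps.
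\end{proof}

\section{Structure of Collet--Eckmann transformations}\label{sec:structure}
\begin{defn}
An $f$-invariant probability measure $\nu$ on $X$ is \emph{stochastic} if $\nu\ll\mu$ and $\nu$ is the average of the images of a measure $\nu_0$ under $f^0,\ldots,f^{N-1}$, where $\nu_0$ is $f^N$-invariant and $(f^N,\nu_0)$ has Bernoulli natural extension and exponential decay of correlations for H\"older functions.
\end{defn}

\begin{theorem}\label{thm:structure}
Let $f\in\C^3(X)$ be Collet--Eckmann. Then there are finitely many trapping balls and finitely many stochastic measures such that the orbit of $\mu$-almost every point of $X$ leaves $X$, enters one of these balls, or is equidistributed for one of these measures.
\end{theorem}
\begin{proof}
Take a frame as in Proposition~\ref{prop:frame}. We use only that the sinks consist of trapped points and that each $c\in C$ lies in $J(f)$. By compactness, finitely many trapping balls account for the orbits that enter a sink and stay in $X$. We must describe almost all of the orbits that avoid the sinks.

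By the first half of \eqref{eq:CE}, the ball $V_c(j)$ has a target and $\tau(V_c(j))=O(1+j)$. The target is not in a sink, and by the second half of \eqref{eq:CE} its depth is $O(\log(2+j))$. So there is a $k_0\geq1$ such that, in the chain of a ball of depth $k$, all later members have depth at most $\max(k/2,k_0)-1$. An infinite chain would be eventually periodic and would give a trapping ball about some $c\in C$. Hence all chains are finite. Since depths decrease geometrically until they are below $k_0$,
\begin{equation}\label{eq:duration}
\sigma(U_c(k))=O(1+k).
\end{equation}

Let $\mathcal S$ be the finite set of large balls and central balls of depth at most $k_0$. Fix $i_0$ such that a ball of generation $i_0$ in a member of $\mathcal S$ is smaller than every member of $\mathcal S$. Choose $x$ uniformly at random in some $L\in\mathcal S$. Let $B_i$ be the ball of generation $i$ in $L$ containing $x$, and let $k^{(i)}$ be the depth of its target. Let $n$ be the first index such that $T(B_n)$ is a sink, or $n\geq i_0$ and $T(B_n)\in\mathcal S$.

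By Lemma~\ref{lem:child} and \eqref{eq:duration}, each step before $n$ is of one of two kinds. Steps of the first kind have conditional probability at most $1/q$, raise the depth by $1$, and do not change $\tau$. Steps of the second kind satisfy
\[ k^{(i+1)}\leq\max(k^{(i)}/2,k_0),\qquad\tau(B_{i+1})-\tau(B_i)=O(1+k^{(i)}). \]
Above $k_0$ the depth is thus dominated by a simple random walk with negative drift, so $n$ has an exponential tail. The total increase of the depth in $n$ steps is $O(n)$, and a step of the second kind from a depth $k>2k_0$ lowers it by at least $k/2$. Therefore $\tau(B_n)=O(n)$.

We have partitioned each $L\in\mathcal S$, up to a null set, into balls that are mapped by similarities onto sinks or onto strictly bigger members of $\mathcal S$, in a time with an exponential tail. Similarities preserve normalized Haar measure, so iterating gives a finite Markov chain on $\mathcal S$, with the sinks added as absorbing states. Choose one ball $L$ in each recurrent class in $\mathcal S$. Every live cell has its target in $\mathcal S$. So almost every point of $X$ is carried, by one of countably many similarities, into a sink or into a chosen ball.

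For a chosen ball $L$, the first return of the Markov chain to $L$ gives a partition $I$ of $L$, up to a null set, into proper sub-balls $B$ with $f^{R(B)}(B)=L$. The return time $R$ has an exponential tail, because the chain is finite and the time of each step has an exponential tail. Give $B$ the weight $\mu(B)/\mu(L)$ and form the tower. If $x(\omega)\in L$ is the point with itinerary $\omega$, then $(\omega,n)\mapsto f^n(x(\omega))$ semiconjugates $F$ to $f$. As $f^n$ is a similarity on $B$ for $n\leq R(B)$, this map pulls H\"older functions back to H\"older functions, and sends the measure on the tower to a measure $\nu\ll\mu$. By Proposition~\ref{prop:tower}, $\nu$ is stochastic, and by the ergodic theorem almost every point of $L$ is equidistributed for it.
\end{proof}

\section{Full families of $\C^3$ maps}\label{sec:full}
Fix a frame with $m\geq1$, and choose for each live cell $Q$ a live cell $Q'\subseteq Q^\dagger$. An adapted map $g$ has a unique system of \emph{anchors} $a_Q\in Q$, one for each live cell, with
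\begin{equation}\label{eq:anchors}
g'(a_Q)=0\ \text{ for critical }Q,\qquad g(a_Q)=a_{Q'}\ \text{ for regular }Q.
\end{equation}
Indeed, by condition (iii) on frames, the inverse branches of $g$ along a cycle of regular cells for $Q\mapsto Q'$ compose to a strict contraction. Put
\[ S=\prod_{c\in C}B_{r_c}(0),\qquad\|s\|=\max_c\frac{|s_c|}{qr_c},\qquad y(g)=\big(v_c-a_{U_c'}\big)_{c\in C}\in S. \]

Let $g_Q(z)=g(a_Q+z)-g(a_Q)$ for $|z|\leq\rad Q$. Given two adapted maps $g$ and $h$, write $\Delta$ for the difference between the values of a quantity at $g$ and at $h$. Let $\Theta(g,h)$ be the least number $\Theta$ such that
\begin{align*}
|\Delta(a_Q-a_R)|&\leq\Theta\,|a_Q-a_R|&&\text{for all live cells }Q,R,\\
|\Delta g_Q[z,z']|&\leq\Theta\,\lambda_Q&&\text{for regular $Q$ and all }z,z',\\
|\Delta g_Q[z,z',z'']|&\leq\Theta\,\lambda_Q&&\text{for critical $Q$ and all }z,z',z''.
\end{align*}

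\begin{remark}\label{rem:theta}
We record two properties for later use.
\begin{enumerate}
\item The anchors are locally Lipschitz functions of $g$. So, near a given adapted map, both $\Theta(g,h)$ and $\|y(g)-y(h)\|$ are $O(\|g-h\|)$.
\item For $s\in S$, adding $\sum_cs_c\one_{U_c}$ to an adapted map gives an adapted map with the same anchors and the same $g_Q$, and adds $s$ to $y$.
\end{enumerate}
\end{remark}

\begin{defn}
A \emph{full family} is a family $(g_s)_{s\in S}$ of adapted maps with $y(g_s)=s$ and $\Theta(g_s,g_{s'})\leq\|s-s'\|$ for all $s,s'\in S$.
\end{defn}

\begin{theorem}\label{thm:full}
In a full family, almost every $g_s$ has one of the following properties:
\begin{enumerate}
\item Some $c\in C$ is trapped, or its orbit enters a sink;
\item Every $c\in C$ satisfies \eqref{eq:CE}.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. We fix a full family, and regard $c$, $v_c$, $a_Q$, $U_c(k)$ and $V_c(j)$ as functions of $s$.

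Suppose we are given integers $j_c\geq0$, which will count the digits of $v_c$ read so far. We call $U_c(\lfloor j_c/2\rfloor)$ the \emph{core} at $c$; it is the set of points of $U_c$ mapped into $V_c(j_c)$. A ball is \emph{old} if it is large, or if it is $U_c(k)$ with $2k+1<j_c$. Thus the old central balls are those properly containing a core. A ball is \emph{clear} if it has a target, its iterates before the target miss the cores, and the target is not properly contained in a core.

\begin{defn}
A \emph{piece} consists of a compact set $P\subseteq S$, integers $j_c\geq0$, a set $\Lambda$ of maps $P\to X$ called \emph{sections}, and sections $w_c$ for $c\in C$. Writing
\[ y_c=v_c-w_c,\qquad d_P(s,s')=\max_c\frac{|y_c(s)-y_c(s')|}{q\rad V_c(j_c)}, \]
we require the following.
\begin{enumerate}
\item[(P1)] The map $(y_c)_c$ is a measure-preserving homeomorphism of $P$ onto $\prod_cB_{\rad V_c(j_c)}(0)$, and $\|s-s'\|\leq d_P(s,s')$.
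\item[(P2)] The set $\Lambda$ is maximal subject to these conditions: it contains the anchors; its members take values in live cells; if $x\in\Lambda$ is not one of the critical points, then $s\mapsto g_s(x(s))$ is in $\Lambda$; and for all $x,x'\in\Lambda$ and $s,s'\in P$,
\begin{equation}\label{eq:coherent}
|(x-x')(s)-(x-x')(s')|\leq d_P(s,s')\,|(x-x')(s)|.
\end{equation}
\item[(P3)] For every $s\in P$, each $V_c(j)$ with $j<j_c$ is clear and has an old target, and each old ball has a finite chain.
\end{enumerate}
\end{defn}

The set $S$ is a piece, with $j_c=0$, $w_c=a_{U_c'}$, and $\Lambda$ supplied by Zorn's lemma.

Since $d_P\leq1/q$, the distance between two sections is constant on $P$. So a section $x$ stays in one cell, and $|g_s'(x(s))|$ is constant. It follows that a ball $B_r(x(s))\subseteq X$ behaves in the same way for all $s\in P$. That is, the existence of its target, the time $\tau$, the target itself (as a large ball or as a pair $(c,k)$), and the property of being clear do not depend on $s$. Its target is never in a sink. This applies to the balls $V_c(j)$ with $j\leq j_c$, which are centered at $w_c$.

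\begin{lemma}\label{lem:pullback}
Let $P$ be a piece and $s_0\in P$. Suppose that $x_0$ lies in a live cell, outside the cores of $g_{s_0}$, and that $g_{s_0}(x_0)=w(s_0)$ for a section $w$. Then $x_0$ is the value of a section at $s_0$.
\end{lemma}
\begin{proof}
Suppose not, and let $Q$ be the cell containing $x_0$. We will construct $x:P\to Q$ with $x(s_0)=x_0$ and $g_s(x(s))=w(s)$, satisfying \eqref{eq:coherent} for all $x'\in\Lambda$. This contradicts maximality. It is enough to treat the sections $x'$ with values in $Q$, since for the others we may write $x-x'=(x-a_Q)+(a_Q-x')$.

Fix $s,s'\in P$ and put $d=d_P(s,s')$. For a nowhere vanishing function $u$ on $P$ let $\rel u=|u(s')/u(s)-1|$, and let $\rel0=0$. For any $\eta<1$, the nowhere vanishing functions with $\rel u\leq\eta$ form a group under multiplication. We write $z=x-a_Q$, $z'=x'-a_Q$ and $w'=g(x')$, and we must show that $\rel{z-z'}\leq d$.

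\smallskip
\noindent{\it Case 1: $Q$ is regular.}\\
The section $w$ stays in $Q^\dagger$, so it has a unique preimage $x$ in $Q$, and
\[ w-w'=(z-z')\,g_Q[z,z']. \]
We have $\rel{w-w'}\leq d$. The inequality $\Theta(g_s,g_{s'})\leq d$ and the bound on second divided differences give
\[ \rel{g_Q[z,z']}\leq\max\Big(d,\frac{|z(s)-z(s')|}{q\rad Q},\frac{|z'(s)-z'(s')|}{q\rad Q}\Big). \]
The right side is less than $1$, and is at most $\max(d,\rel z/q,\rel{z'}/q)$. Taking $x'=a_Q$ gives $\rel z\leq\max(d,\rel z/q)$, so $\rel z\leq d$. For general $x'$ we know that $\rel{z'}\leq d$, and we conclude that $\rel{z-z'}\leq d$.

\smallskip
\noindent{\it Case 2: $Q=U_c$.}\\
As $x_0$ is outside the core, $|w-w_c|\geq q\rad V_c(j_c)$. By the definition of $d_P$, the function $w-v_c=(w-w_c)-y_c$ therefore satisfies $\rel{w-v_c}\leq d$. In particular it stays in one coset of $1+\pp$. Put $z_0=x_0-c(s_0)$. Since $\Theta<1$, every $g_Q$ in the family maps $z_0(1+\pp)$ by a similarity onto this coset. This defines $z$, with values in $z_0(1+\pp)$, such that
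\[ w-v_c=z^2g_Q[0,0,z]. \]
We have $\rel{z^2}=\rel z$ because $p$ is odd. As in Case 1, $\rel{g_Q[0,0,z]}\leq\max(d,\rel z/q)$, and so $\rel z\leq d$. This settles the case in which $|z-z'|=\max(|z|,|z'|)$. Otherwise $z'\in z(1+\pp)$, and by \eqref{eq:dd}
\[ \frac{w-w'}{z-z'}=z\,g_Q[0,0,z]+z'g_Q[0,z,z']. \]
Both summands satisfy $\rel\cdot\leq d$. They lie in the same coset of $1+\pp$, so their sum has the same absolute value as each of them, and it too satisfies $\rel\cdot\leq d$. Hence $\rel{z-z'}\leq d$.
\end{proof}

\begin{lemma}\label{lem:clear}
Let $P$ be a piece and $s\in P$. Then:
\begin{enumerate}
\item A clear ball whose target is not in a sink contains the value of a section. If the target is central, the point sent to the critical point is such a value.
\item The children of a clear ball with an old target are clear.
\item The ball $V_c(j_c)$ is clear, and its target is old or a core.
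\item If each $w_c$ is replaced by a section with values in $V_c(j_c)$, then $d_P$ is unchanged and (P1) still holds.
\end{enumerate}
\end{lemma}
\begin{proof}
\mbox{}\\
\noindent{\bf (i):} The target contains an anchor. Pull it back using Lemma~\ref{lem:pullback}.

\noindent{\bf (ii):} By (P3), the chain $Z_1,\ldots,Z_l$ of the target is finite and consists of old balls, and the balls $g_*Z_i$ are clear. The central child of an old central ball contains the core, and the other children miss it. Now apply Lemma~\ref{lem:child}.

\noindent{\bf (iii):} For $j_c=0$ the ball is large or a live cell, hence clear. For $j_c>0$ use (P3) and (ii). As the ball contains $w_c$, its target is not in a sink.

\noindent{\bf (iv):} By \eqref{eq:coherent}, we change $y_c$ by a function whose increments are at most $d_P(s,s')\rad V_c(j_c)$. In the norm defining $d_P$, the change of coordinates is thus the identity plus a $(1/q)$-Lipschitz map. So it is an isometry of the compact product of balls into itself. Such an isometry is onto and permutes the balls of each radius for this norm, so it preserves Haar measure.
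\end{proof}

We now subdivide pieces. Call $c$ \emph{ready} in $P$ if the target of $V_c(j_c)$ is old. In that case choose a section $w$ in each child of $V_c(j_c)$ that contains one; this makes sense independently of $s$. Put
\[ P_w=\{s\in P:|v_c(s)-w(s)|\leq\rad V_c(j_c+1)\}. \]
By Lemma~\ref{lem:clear}(iv), each of these disjoint sets has relative measure $1/q$ in $P$.

We make $P_w$ into a piece by raising $j_c$ by $1$, replacing $w_c$ by $w$, and enlarging the set of restricted sections to a maximal one. The metric can only increase, so (P1) and (P2) hold. Clear balls stay clear and old balls stay old. The only possible new old ball is a ball $Z$ with $g_*Z=V_c(j_c)$, and the next member of its chain was already old. So (P3) holds by Lemma~\ref{lem:clear}(iii).

If $s\in P$ lies in no $P_w$, then $V_c(j_c+1)$ is clear and contains no value of a section. By Lemma~\ref{lem:clear}(i), the orbit of $c$ enters a sink, and we discard $s$.

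Starting from $S$, we repeat this operation, always using a ready $c$ with $j_c$ least, and stopping if no $c$ is ready. Let $E$ be the set of $s$ for which the process goes on forever and every $j_c$ tends to infinity. For $s\in E$, every $V_c(j)$ has a large or central target, and all chains are finite.

\begin{lemma}\label{lem:notE}
If $s\notin E$, then alternative (i) of Theorem~\ref{thm:full} holds.
\end{lemma}
\begin{proof}
We may assume that $s$ is never discarded. Let $C_0\neq\emptyset$ be the set of $c$ for which $j_c$ stays bounded. By the rule of selection, from some stage on no $c\in C_0$ is ready. So the target of the final ball $V_c(j_c)$ is, from that stage on, the core at some $c'$. In particular $c'\in C_0$. An iterate of $g_s$ then maps $V_c(j_c)$ into $V_{c'}(j_{c'})$, with Lipschitz constant at most the ratio of the radii. A cycle of the map $c\mapsto c'$ gives a trapping ball containing some $v_c$.
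\end{proof}

At each subdivision we single out one of the pieces $P_w$. If the target of $V_c(j_c)$ is central, we take the one corresponding to its central child, which exists by Lemma~\ref{lem:clear}(i). Otherwise we take any one. Define the \emph{coin} $\eps_{c,j_c}$ to be $1$ on this piece and $0$ on the rest of $P$.

The pair $(c,j_c)$ is determined by the current piece and has not been used before, and the coin equals $1$ with conditional probability $1/q$. Give independent auxiliary values with the same law to the coins that are never tossed. Then all the $\eps_{c,j}$ are independent with this law, and so are the $\eps_{c,j}$ with $j\geq j_c$ after conditioning on a piece. Let $W_c$ be the reflected walk of $(\eps_{c,j})_{j\geq0}$, and for $s\in E$ let $k_c(j)$ be the depth of $T(V_c(j))$.

\begin{prop}\label{prop:depth}
For almost every $s\in E$, we have $\sup_{c,j}\big(k_c(j)-W_c(j)\big)<\infty$.
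\end{prop}
\begin{proof}
Let $E_0\subseteq E$ be the set where the supremum is infinite. It belongs to the $\sigma$-algebra generated by the pieces of the process. By the martingale convergence theorem, it suffices to bound the relative measure of $E_0$ in every such piece $P$ by a constant less than $1$. Until the end of the proof, the words old, clear and core refer to $P$.

Put $o_1=6$, $o_{i+1}=2^mo_i+7$, and $N=2^mo_m$. Draw an edge $c\to c'$ if some clear ball of generation at most $N$ in $V_c(j_c)$ has the core at $c'$ as its target. Such a ball is centered at a section that is sent to $c'$, so this graph does not depend on $s\in P$.

\smallskip
\noindent{\it Case 1: the graph has a cycle, possibly a loop.}\\
For each edge $c\to c'$ of a simple cycle, let $x_c$ be the section just mentioned. By Lemma~\ref{lem:clear}(iv), the set of $s$ with
\[ |v_c-x_c|\leq\rad V_c(j_c+2N)\qquad\text{for all $c$ on the cycle} \]
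has relative measure at least $q^{-2Nm}$. For such $s$, the target of $V_c(j_c+2N)$ is $U_{c'}(k)$ with $k\geq\lfloor j_{c'}/2\rfloor+N$, and so $g_*U_{c'}(k)\subseteq V_{c'}(j_{c'}+2N)$. Thus all iterates of $V_c(j_c+2N)$ under $g_*$ lie inside cells. The chain of its target is therefore not finite, and $s\notin E$.

\smallskip
\noindent{\it Case 2: the graph has no cycle.}\\
Identify $C$ with $\{1,\ldots,m\}$ so that $c\to c'$ implies $c<c'$. Let $s\in P\cap E$. Give $U_c(k)$ the \emph{height} $2k+1-j_c-o_c$, and give large balls height $-\infty$. Let $H_c(i)$ be the height of the target of $V_c(j_c+o_c+i)$. In a chain, a central ball at $c$ of height $i$ is followed by a ball of height $H_c(i)$. We first show that
\begin{equation}\label{eq:start}
H_c(i)\leq-6\qquad\text{for }-j_c-o_c\leq i\leq0.
\end{equation}
Old balls have height at most $-7$. So by (P3) we need only consider the balls $V_c(j)$ of generation at most $o_c$ in $V_c(j_c)$.

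Let $B$ be any ball of generation $n\leq N$ in $V_c(j_c)$ whose target is central and not old. Descend from $V_c(j_c)$ to $B$ one generation at a time, and stop at the first ball whose target is not old. By Lemma~\ref{lem:clear}, this ball is clear. Its target is not in a sink, as that of $B$ is not. So its target is the core at some $c'$, and $c\to c'$. Thus $B$ is carried onto a ball $B_1$ of generation at most $n$ in this core. If $B_1$ is central, it is the target of $B$, and its depth $k$ satisfies $2k+1\leq j_{c'}+2n+1$. If not, let $\rho$ be the radius of the core and $\lambda=\lambda_{U_{c'}}$. Then $\dist(B_1,c')\geq q\rad B_1$ and $\lambda\rho^2\geq q^{-1}\rad V_{c'}(j_{c'})$, so
\[ \rad g_s(B_1)\geq\lambda\rho^2q^{1-2n}\geq q^{-2n}\rad V_{c'}(j_{c'}). \]
Hence $g_s(B_1)$ has generation at most $2n$ in $V_{c'}(j_{c'})$, and it has the same target as $B$.

If we start with $n\leq o_c$, we can repeat this argument. The index in $C$ increases each time, so there are fewer than $m$ repetitions and the generation never exceeds $N$. We end with a target at some $c'>c$, of height at most $2^mo_c+1-o_{c'}\leq-6$. This proves \eqref{eq:start}.

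Let $W_c'$ be the reflected walk of the coins $\eps_{c,j}$ with $j\geq j_c+o_c$. By Lemma~\ref{lem:walk}(i), with conditional probability at least $2^{-m}$ we have $2W_c'(i)\leq i$ for all $c$ and $i$. We claim that on this event, for $s\in E$,
\begin{equation}\label{eq:dominate}
H_c(i)\leq2W_c'(i)-4\qquad\text{for all $c$ and all }i\geq0.
\end{equation}
For $i=0$ this follows from \eqref{eq:start}. Assume it up to $i$, for all $c$. Then in any chain a ball of height $h\leq i$ is followed by one of height at most $\max(h-4,-6)$, and the same bound holds for all later members. Apply Lemma~\ref{lem:child} to $V_c(j_c+o_c+i)$, whose target has height at most $i-4$. In case (i) of that lemma, the coin is $1$ and $H_c(i+1)=H_c(i)+2$. In cases (ii) and (iii), $H_c(i+1)\leq\max(H_c(i)-2,-4)$, since critical cells have height at most $-5$. Either way \eqref{eq:dominate} holds for $i+1$.

Finally, $W_c'(i)\leq W_c(j_c+o_c+i)$. So \eqref{eq:dominate} implies $s\notin E_0$, and the relative measure of $E_0$ is at most $1-2^{-m}$.
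\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By Lemma~\ref{lem:notE}, it suffices to prove (ii) for almost every $s\in E$. By Proposition~\ref{prop:depth} and Lemma~\ref{lem:walk}(ii), we may assume that
\begin{equation}\label{eq:depths}
k_c(j)=O(\log j),\qquad\sum_{i<j}k_c(i)^3=O(j).
\end{equation}
Below, $A$ denotes various constants depending on $s$. Put $t(j)=\max_c\tau(V_c(j))$, a non-decreasing function. Chains are finite, and by \eqref{eq:depths} the depth at least halves at each step of a chain until it falls below a constant. Hence
\[ \sigma(U_c(k))\leq A+k\big(1+t(2k+1)\big). \]
Summing the bound of Lemma~\ref{lem:child}, we get $t(j)\leq Aj\log j\,\big(1+t(\lceil A\log j\rceil)\big)$ for $j\geq2$, and so $t(j)=O(j^2)$ by induction. Then $\sigma(U_c(k))=O(1+k^3)$. Summing again and using \eqref{eq:depths} gives $t(j)=O(j)$. Since depths halve along chains, \eqref{eq:duration} follows.

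Fix $c$ and write $\tau_j=\tau(V_c(j))$. We now know that $\tau_j=O(j)$, that $\tau_{j+1}-\tau_j=O(\log j)$, and that $\rad T(V_c(j))\geq j^{-A}$ for large $j$. As $|g_s'|$ is bounded, the last fact also gives $j=O(\tau_j)$. For $\tau_j\leq n<\tau_{j+1}$, the ball $g_s^n(V_c(j+1))$ is not terminal, so it contains no critical point. It reaches its target in $O(\log j)$ steps, so its radius satisfies
\[ q^{-j-1}r_c\,|(g_s^n)'(v_c)|\geq j^{-A}. \]
Since $n$ and $j$ are comparable, both halves of \eqref{eq:CE} follow.
\end{proof}

\section{Typical smooth and analytic maps}\label{sec:smooth}
Let $G\subseteq\C^3(X)$ be a compact $\OO$-submodule, let $KG$ be its linear span, and let $f_0\in\C^3(X)$. We give $f_0+G$ the Haar measure of $G$.

\begin{defn}
A Morse map $f\in f_0+G$ is \emph{transverse} if there are a frame for $f$ as in Proposition~\ref{prop:frame} and functions $u_c\in KG$, $c\in C$, such that
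\[ \Theta(g,h)\leq\|y(g)-y(h)\|=\max_c|t_c| \]
for all $g,h\in f_0+KG$ near $f$ with $g-h=\sum_ct_cu_c$. (There is no condition when $C=\emptyset$.)
\end{defn}

\begin{prop}\label{prop:transverse}
Almost every transverse map in $f_0+G$ is Collet--Eckmann.
\end{prop}
\begin{proof}
For $m\geq1$ let $\mathcal B_m$ be the Borel set of Morse maps $g$ that have exactly $m$ critical points in $J(g)$ and are not Collet--Eckmann. As $G$ is second countable, it suffices to show that $\mathcal B_m$ is null near each transverse $f\in\mathcal B_m$. Choose a ball $\mathcal N$ about $f$ in $f_0+KG$ on which the transversality relation holds, and whose members are Morse, are adapted, and have all points of all sinks trapped.

Fix $g\in\mathcal N$, and consider the slice of maps $g+\sum_ct_cu_c$ that lie in $\mathcal N$. Then $y$ is an isometry from the corresponding set of $t\in K^m$ onto a compact set $S_0\subseteq S$. Write $h_s$ for the member of the slice with $y(h_s)=s$.

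There is a $1$-Lipschitz retraction $s\mapsto s^*$ of $S$ onto $S_0$. To construct it, fix a point of $S_0$ in each ball of $(S,\|\cdot\|)$ that meets $S_0$, and send $s\notin S_0$ to the point fixed in the smallest such ball containing $s$. By Remark~\ref{rem:theta}(ii),
\[ g_s=h_{s^*}+\sum_c(s_c-s_c^*)\one_{U_c} \]
is a full family, and it contains the slice. Apply Theorem~\ref{thm:full}. A member of the slice satisfying alternative (i) has fewer than $m$ critical points that are not trapped, and one satisfying (ii) is Collet--Eckmann. So $g+\sum_ct_cu_c\notin\mathcal B_m$ for almost every small $t$.

For small $t$, translation by $\sum_ct_cu_c$ preserves $\mathcal N\cap(f_0+G)$ and its measure. Fubini's theorem completes the proof.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $G\subseteq\C^3(X)$ be a compact $\OO$-submodule with dense linear span, and let $f_0\in\C^3(X)$. Then almost every $f\in f_0+G$ is Collet--Eckmann, and so has the structure described in Theorem~\ref{thm:structure}.
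\end{theorem}
\begin{proof}
By density, $G$ contains a function whose derivative has no zero. By Lemma~\ref{lem:sard} and Fubini's theorem, almost every $f$ is Morse. We show that every Morse $f$ is transverse. Take a frame as in Proposition~\ref{prop:frame} and $e_c\in K$ with $|e_c|=qr_c$. Choose $u_c\in KG$ very close to $e_c\one_{U_c}$. Let $g,h$ be near $f$, with $g-h=\sum_ct_cu_c$, and put $h_1=h+\sum_ct_ce_c\one_{U_c}$. By Remark~\ref{rem:theta}(ii), we have $\Theta(h,h_1)=0$ and $\|y(h_1)-y(h)\|=\max|t_c|$. By Remark~\ref{rem:theta}(i), both $\Theta(g,h_1)$ and $\|y(g)-y(h_1)\|$ are at most $q^{-1}\max|t_c|$. So $f$ is transverse, and Proposition~\ref{prop:transverse} applies.
\end{proof}

\begin{example}
Let $n_k\geq0$ be integers with $k^3p^{-n_k}\to0$, and choose $a_k\in p^{n_k}\ZZ_p$ independently and uniformly. By the description of $\C^3(\ZZ_p)$ in terms of Mahler coefficients \cite[\S54]{Schikhof}, the series
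\[ f(x)=\sum_{k\geq0}a_k\binom xk \]
form a compact module with dense span. So, almost surely, $f:\ZZ_p\to\ZZ_p$ is Collet--Eckmann. Suitable $n_k$ give random maps of class $\C^r$ for any $3\leq r\leq\infty$, and $n_k=k^2$ gives random entire functions.
\end{example}

\begin{remark}
Palis's conjecture is usually phrased for families. Let $(f_t)_{t\in\OO^n}$ be any continuous family in $\C^3(X)$. By Theorem~\ref{thm:smooth} and Fubini's theorem, for almost every $g\in G$ the map $f_t+g$ is Collet--Eckmann for almost every $t$.
\end{remark}

\section{Typical polynomial maps}\label{sec:poly}
Polynomials of bounded degree cannot approximate the functions $\one_{U_c}$. We will show that they can nevertheless imitate them, up to a Lipschitz motion of the anchors.

Let $\Omega$ be an algebraic closure of $K$. By a \emph{disc} we mean a set $D=\{z\in\Omega:|z-a|<\rho\}$ with $a\in K$, and we put $\ol D=\{z\in\Omega:|z-a|\leq\rho\}$. A non-constant polynomial $f=\sum_k\gamma_k(z-a)^k\in K[z]$ maps $D$ onto a disc of radius $R=\max_{k\geq1}|\gamma_k|\rho^k$, and maps $\ol D$ onto $\ol{f(D)}$ with Lipschitz constant $R/\rho$. The least $k$ attaining the maximum is the \emph{degree of $f$ on $D$}. In this section $X$ is a ball.

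\begin{defn}
A non-constant polynomial $f\in K[z]$ is \emph{tame on $X$} if its degree is prime to $p$ on every disc that meets $X$ and whose image has radius at most $\rad X$.
\end{defn}

\begin{lemma}\label{lem:partial}
Let $D$ be a disc of radius $\rho$ on which $f$ has degree prime to $p$, and let $R$ be the radius of $f(D)$. Then
\[ \one_D=u+f'\beta\quad\text{on }\Omega, \]
where $u\in K[z]$ has degree less than $\deg f$, and $\beta$ is given on $D$ and on $\Omega\setminus D$ by rational functions over $K$. Moreover $|\beta|\leq\rho/R$, the function $\beta$ is $(1/R)$-Lipschitz, and $|\beta[z,z']|<1/R$ for distinct $z,z'\notin\ol D$.
\end{lemma}
\begin{proof}
We may assume that $D$ is centered at $0$. Factor $f'=h_1h_2$ over $K$, with the zeros of $h_1$ in $D$ and those of $h_2$ outside $D$. Write $1=p_1h_2+p_2h_1$ with $\deg p_1<\deg h_1$. Put $u=p_1h_2$, and let $\beta=p_2/h_2$ on $D$ and $\beta=-p_1/h_1$ off $D$. The identity follows.

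For some $\rho_1<\rho$ we have expansions
\[ \frac{p_2}{h_2}=\sum_{k\geq0}\beta_kz^k\quad(|z|<\rho),\qquad\frac{p_1}{h_1}=\sum_{k<0}\beta_kz^k\quad(|z|>\rho_1). \]
Their sum is the Laurent series of $1/f'$ on the annulus $\rho_1<|z|<\rho$. There $|f'(z)|=\max_k|k\gamma_k||z|^{k-1}$, and this tends to $R/\rho$ as $|z|\to\rho$ because the degree is prime to $p$. Cauchy's inequalities give $|\beta_k|\rho^k\leq\rho/R$ for all $k$. The bounds on $D$ and on its complement follow term by term. For $z\in D$ and $z'\notin D$, use $|z-z'|\geq\rho$.
\end{proof}

\begin{prop}\label{prop:polytrans}
Suppose that $f_0+KG$ is the space of polynomials of degree at most $d$. Then every $f\in f_0+G$ that is Morse and tame on $X$ is transverse.
\end{prop}
\begin{proof}
For a ball $Y$ let $D_Y$ be the disc of radius $\rad Y^+$ containing $Y$, so that $D_Y\cap K=Y$ and $\ol{D_Y}\cap K=Y^+$. Take a frame as in Proposition~\ref{prop:frame}; we may assume that $C\neq\emptyset$. If the number $\delta$ in its proof is small, the inequalities defining regular and quadratic hold also on the balls of radius $\delta$ in $\Omega$ centered in $X$. Then $f(D_Q)=D_{Q^\dagger}$ for every live cell $Q$.

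\smallskip
\noindent{\it Step 1: the pullback operator.}\\
Let $\mathcal Y$ be the set of live cells and large balls other than $X$. Choose an anchor $a_Y\in Y$ for each $Y\in\mathcal Y\cup\{X\}$. For $b\in K^{\mathcal Y}$ put
\[ \|b\|=\max_Y\frac{|b_Y|}{\rad Y^+},\qquad\alpha_b=\sum_Yb_Y\one_{D_Y}. \]
For a function $\beta:X\to K$ put $(\partial\beta)_Y=\beta(a_Y)-\beta(a_{Y^+})$. Then $\|\partial\beta\|$ is at most the Lipschitz constant of $\beta$, and by telescoping $\alpha_{\partial\beta}=\beta-\beta(a_X)$ at every anchor.

The set $f^{-1}(D_Y)$ is a finite disjoint union of open balls of $\Omega$, each mapped onto $D_Y$. Those that meet $X$ are discs, and we denote the set of these by $\mathcal D_Y$. Put
\[ \psi_b=\sum_Yb_Y\sum_{D\in\mathcal D_Y}\one_D, \]
so that $\psi_b=\alpha_b\circ f$ on $X$. By tameness and Lemma~\ref{lem:partial}, we have $\psi_b=u_b+f'\beta_b$, where $u_b$ and $\beta_b$ are linear in $b$, and $\beta_b$ is $\|b\|$-Lipschitz on $\Omega$. So the operator $Mb=\partial\beta_b$ has norm at most $1$.

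Write $M$ as a matrix over $\OO$, using coordinate vectors scaled to have norm $1$. Suppose that the entry leading from $Y$ to $Y_1$ is a unit. By the bounds of Lemma~\ref{lem:partial}, there is a $D\in\mathcal D_Y$ such that $\rad Y_1^+$ is at most the radius of $D$, and $Y_1^+$ meets $\ol D$. Hence $\ol{D_{Y_1}}\subseteq\ol D$, and $f(\ol{D_{Y_1}})\subseteq\ol{D_Y}$. A cycle of unit entries would therefore make some large ball $Y^+$ trapping, although it meets $J(f)$. So $M$ is nilpotent modulo $\pp$, and $1-M$ is an invertible isometry.

\smallskip
\noindent{\it Step 2: the polynomials $u_c$.}\\
Fix $c\in C$ and $e_c\in K$ with $|e_c|=qr_c$. This is the radius of $f(D_{U_c})$, and $f$ has degree $2$ on $D_{U_c}$. So Lemma~\ref{lem:partial} gives $e_c\one_{D_{U_c}}=\tilde u+f'\tilde\beta$ with $\tilde\beta$ $1$-Lipschitz. Put
\[ b=(1-M)^{-1}\partial\tilde\beta,\qquad\beta=\beta_b+\tilde\beta,\qquad u_c=u_b+\tilde u+\beta(a_X). \]
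Then $\|b\|\leq1$, the function $\beta$ is $1$-Lipschitz, and $\partial\beta=b$. Thus $\alpha_b+\beta(a_X)=\beta$ at the anchors, and
\begin{equation}\label{eq:cohom}
u_c+f'\beta=\psi_b+e_c\one_{D_{U_c}}+\beta(a_X)\quad\text{on }\Omega.
\end{equation}

\smallskip
\noindent{\it Step 3: derivatives in the direction $u_c$.}\\
By the implicit function theorem, the anchors are analytic functions of the coefficients near $f$. Denote by a dot the derivative at $f$ in the direction $u_c$. For a regular cell $Q$, \eqref{eq:cohom} gives $u_c(a_Q)+f'(a_Q)\beta(a_Q)=\beta(a_{Q'})$. For a critical cell, differentiating \eqref{eq:cohom} gives $u_c'(a_Q)+f''(a_Q)\beta(a_Q)=0$. These are the linearizations of \eqref{eq:anchors}, which have a unique solution. So $\dot a_Q=\beta(a_Q)$, and
\begin{equation}\label{eq:d1}
|\dot a_Q-\dot a_R|\leq|a_Q-a_R|.
\end{equation}
For $c'\in C$, \eqref{eq:cohom} gives $\dot y_{c'}=e_c\one_{U_c}(c')+\alpha_b(v_{c'})-\alpha_b(a_{U_{c'}'})$. As $\alpha_b$ is $1$-Lipschitz,
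\begin{equation}\label{eq:d2}
|\dot y_{c'}-e_c\one_{U_c}(c')|\leq r_{c'}.
\end{equation}

Now let $Q$ be a live cell, let $\rho$ and $R$ be the radii of $D_Q$ and $f(D_Q)$, and write $f_Q=\sum_{k\geq1}\gamma_kz^k$. Then $\dot f_Q(z)=\varphi(a_Q+z)-\varphi(a_Q)$, where
\[ \varphi=u_c+\beta(a_Q)f'=\psi_b+e_c\one_{D_{U_c}}+\beta(a_X)-f'\cdot\big(\beta-\beta(a_Q)\big). \]
On $D_Q$, the last term is bounded by $R$ and the middle two are constant. If $D\in\mathcal D_Y$ and $\one_D$ is not constant on $D_Q$, then $D\subseteq D_Q$, so $D_Y\subseteq f(D_Q)$ and $|b_Y|\leq R$. Hence $|\varphi-\varphi(a_Q)|\leq R$ on $D_Q$, and Cauchy's inequalities give
\begin{equation}\label{eq:d3}
|\dot\gamma_k|\rho^k\leq R\qquad(k\geq1).
\end{equation}

The estimates \eqref{eq:d1}--\eqref{eq:d3} concern finitely many analytic, hence strictly differentiable, functions of the coefficients. So they pass to the increments of these functions between polynomials $g,h$ near $f$ with $g-h=\sum_ct_cu_c$, with the right sides multiplied by $\max|t_c|$. From \eqref{eq:d2} we get $\|y(g)-y(h)\|=\max|t_c|$. Since $\lambda_Q=R/\rho$ for regular $Q$ and $\lambda_Q=R/\rho^2$ for critical $Q$, from \eqref{eq:d1} and \eqref{eq:d3} we get $\Theta(g,h)\leq\max|t_c|$.
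\end{proof}

\begin{theorem}\label{thm:poly}
Let $X\subseteq K$ be a ball and $d\geq1$. With respect to Haar measure on the coefficients, almost every polynomial of degree at most $d$ that is tame on $X$ is Collet--Eckmann on $X$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:sard} with $u(x)=x$, almost every polynomial is Morse on $X$. Apply Propositions~\ref{prop:polytrans} and~\ref{prop:transverse} to the modules of polynomials of degree at most $d$ with coefficients in $\pp^{-n}$, for $n\geq0$.
\end{proof}

\begin{corollary}\label{cor:poly}
\mbox{}
\begin{enumerate}
\item Let $2\leq d<p$. For almost every polynomial of degree $d$ over $K$, almost every orbit in $K$ tends to infinity, enters one of finitely many trapping balls, or is equidistributed for one of finitely many stochastic measures.
\item Let $d\leq q+p-2$. Almost every polynomial of degree at most $d$ over $K$ that maps $\OO$ into itself is Collet--Eckmann on $\OO$.
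\end{enumerate}
\end{corollary}
\begin{proof}
A polynomial of degree less than $p$ is tame on every ball, and orbits leaving a sufficiently big ball about $0$ tend to infinity. So (i) follows from Theorems~\ref{thm:poly} and~\ref{thm:structure}.

For (ii), if $f\in\OO[z]$ then $\OO$ is a trapping ball, and $f$ is Collet--Eckmann as soon as it is Morse. Otherwise $f=ef_1$ with $|e|>1$, where $f_1\in\OO[z]$ has non-zero reduction. This reduction vanishes on all of $\FF_q$, so each point of $\FF_q$ is a root of multiplicity at most $d-q+1<p$. Hence, on a disc of radius $1$ centered in $\OO$, the degree of $f$ is less than $p$ and the image has radius $|e|>1$. Every disc in the definition of tameness lies in one of these discs, so $f$ is tame on $\OO$.
\end{proof}

\begin{remark}
Tameness is common in high degree as well. Let $d\geq p$ and $|e|>1$, and choose $f_1\in\OO[z]$ of degree at most $d$ at random. By the argument just given, $ef_1$ is tame on $\OO$ unless the Taylor coefficients of orders $1,\ldots,p-1$ of the reduction of $f_1$ all vanish at some point of $\FF_q$. This has probability at most $q^{2-p}$, whatever $d$ is.
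\end{remark}

\section{Polynomial maps on $\ZZ_p$ with a recurrent critical point}\label{sec:example}
We finish with an analogue of Jakobson's theorem. It shows that the maps whose critical points are all trapped or eventually periodic need not have full measure, even when they are dense. Our family is a modification of the Bernoulli map $(x^p-x)/p$ of \cite{WS}.

\begin{prop}\label{prop:example}
For $p$ odd and $t\in\ZZ_p$, define $f_t:\ZZ_p\to\ZZ_p$ by
\[ f_t(x)=t+x\cdot\frac{x^p-x}{p}. \]
Its only critical point in $\ZZ_p$ is $0$. There is a closed, nowhere dense set $E\subseteq\ZZ_p$ with $\mu(E)\geq\frac{p-2}{p-1}$ such that:
\begin{enumerate}
\item For $t\notin E$, the critical point is trapped;
\item For almost every $t\in E$, the critical point is recurrent and satisfies \eqref{eq:CE}, and almost every orbit in $\ZZ_p$ is equidistributed for one of finitely many stochastic measures.
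\end{enumerate}
\end{prop}
\begin{proof}
Take as cells the residue classes modulo $p$, with $U=p\ZZ_p$ critical and the others regular. Put $\lambda_Q=p$, $Q^\dagger=\ZZ_p$ and $Q'=U$ for every cell. The polynomial $pf_t$ has integer coefficients and reduces to $x^{p+1}-x^2$, whose derivative equals $-x$ on $\FF_p$. It follows that each $f_t$ is adapted, with $y(f_t)=t$. Between parameters $t$ and $t'$, the anchors of the regular cells move by $|t-t'|/p=\|t-t'\|$. Second divided differences are bounded by $p$, so $(f_t)$ is a full family.

Run the process of Section~\ref{sec:full}, dropping the subscript $c$, and let $E$ be the resulting set. There are no sinks, so (i) is Lemma~\ref{lem:notE}. Each subdivision multiplies $d_P$ by $p$, so the pieces at stage $j$ are balls of radius $p^{-j}$. When the target of $V(j)$ is $\ZZ_p$, let us single out the child mapped onto $U$.

Put $h(j)=2k+1$ if $T(V(j))=U(k)$, and $h(j)=-1$ if $T(V(j))=\ZZ_p$. The process continues past stage $j$ exactly when $h(j)<j$. As long as it continues, depths decrease strictly along the chains of old balls. So by Lemma~\ref{lem:child},
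\[ h(j+1)=h(j)+2\ \text{ if }\eps_j=1,\qquad h(j+1)\leq h(j)\ \text{ if }\eps_j=0. \]
Thus $h(j)\leq2(\eps_0+\cdots+\eps_{j-1})-1$, and Lemma~\ref{lem:walk}(i) gives the bound on $\mu(E)$. The set $E$ is closed. Starting from any piece, a long enough run of ones stops the process, so $E$ is nowhere dense.

The proof of Theorem~\ref{thm:full} gives \eqref{eq:CE} for almost every $t\in E$. For almost every $t\in E$ the coins also contain arbitrarily long runs of ones, so $h$ is unbounded and $0$ is recurrent. Finally, \eqref{eq:CE} implies $0\in J(f_t)$, as derivatives are bounded along an orbit that enters a trapping ball. The proof of Theorem~\ref{thm:structure} therefore applies to the present frame. Since there are no sinks, it gives the last assertion.
\end{proof}

\end{document}
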